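\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\cP}{{\mathcal P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dv}{{\rm div}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1.} }
\newcommand{\pf}{\bigskip\noindent{\it Proof.} }
\newcommand{\fin}{\hfill q.e.d.}

\title{On the number of algebraic points of large degree and bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Fix a number field $F$ and a regular curve $X$, projective and flat over $S = {\rm Spec} (\cO_F)$, whose generic fiber is geometrically irreducible of genus $g$. Let $\bar L$ be a smooth hermitian line bundle on $X$ of generic degree $\delta > 0$. Soul\'e \cite{So} studied the least value $e(\bar L , d)$ of $h_{\bar L} (D)/d$ on the irreducible horizontal divisors $D$ of degree $d$, and he showed that $e(\bar L , \infty) = \liminf_d e(\bar L , d)$ is at least $\bar L^2 / 2\delta$. Here we determine how the heights are distributed above this minimum. For a fixed real number $t$ we count the set
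$$
\cP (d,t) = \{ D \ \mbox{irreducible horizontal} \, : \ \deg (D) = d , \ h_{\bar L} (D) \leq dt \}
$$
when $d$ tends to infinity. It is understood that $d$ is a multiple of the index of $X_F$, the g.c.d. of the degrees of its closed points.

\smallskip

Theorem~1 gives the growth rate. For every $t > e(\bar L , \infty)$,
$$
\lim_{d} \frac{\log \# \cP (d,t)}{d^2} = \sigma (t) := \sup \Big\{ \frac{\bar M^2}{2} \, : \ \bar M \ \mbox{nef}, \ \deg (M) = 1 , \ \bar L \cdot \bar M \leq t \Big\} > 0 \, .
$$
The Hodge index theorem bounds $\sigma (t)$ by $\lambda (t) = t/\delta - \bar L^2 / 2\delta^2$, and Soul\'e's inequality is the resulting fact that $\lambda (t)$ is positive. By Theorem~2, almost all divisors in $\cP (d,t)$ are equidistributed, with a limit depending on $t$.

\smallskip

Our main result, Theorem~3, concerns $\# \cP (d,t)$ itself. Suppose that the Chern form of $\bar L$ is positive and that $L$ has nonnegative degree on all vertical curves. Replacing lattice points by volumes in the linear systems of degree $d$ gives a prediction of the form $\Lambda (d,t) = \Lambda (d,0) \exp (d(d+1-g)t/\delta)$. Put
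$$
t_0 = \frac{\bar L^2}{\delta} - \inf_d e(\bar L , d) \, .
$$
We prove that
$$
\frac{\# \cP (d,t)}{\Lambda (d,t)} = 1 + O(1/d) \quad \mbox{if} \ t > t_0 \, , \qquad \frac{\# \cP (d,t)}{\Lambda (d,t)} = O (e^{-cd^2}) \quad \mbox{if} \ t < t_0 \, ,
$$
with $c = c(t) > 0$. Thus the smallest points of the curve decide where the prediction starts to hold. The theorem applies to the Arakelov dualizing sheaf $\bar\omega$ of a semi-stable curve of genus at least two; since $\bar\omega$ is nef \cite{Fa}, we then have $t_0 \leq \bar\omega^2 / (2g-2)$. For the Fubini--Study height on ${\mathbb P}^1_{\ZZ}$, the numbers $\bar L^2 / 2\delta$, $e(\bar L , \infty)$ and $t_0$ are $\frac14$, $\frac12 \log 2$ and $\frac12$. We leave open the endpoints $t = e(\bar L , \infty)$ in Theorem~1 and $t = t_0$ in Theorem~3.

\smallskip

Finally, Theorem~4 gives the growth rate on a projective variety of any dimension. When this rate is positive, almost all points of large degree and height at most $t$ lie on finitely many curves.

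\smallskip

Most earlier counts fix $d$ and let $t$ grow, as Chern--Vaaler \cite{CV} and Masser--Vaaler \cite{MV} do on the projective line. For large $d$, the logarithm of the count is known on the line for the Weil height (Dubickas \cite{Du}) and for algebraic integers with a prescribed distribution (Orloski--Sardari \cite{OS}, where a logarithmic energy plays the role of $\bar M^2$). On general arithmetic varieties, Moriwaki \cite{Mo} found the order of growth of the logarithm of the number of cycles of bounded height. Charles \cite{Ch} and Wilms \cite{Wi} showed that most small sections of high powers of a given ample bundle have irreducible, equidistributed divisors. The variational description of $e(\bar L , \infty)$ which comes with Theorem~1 is known in substance \cite{Ba} \cite{QY} \cite{BMQS}, and $t_0$ is the upper bound for $e(\bar L , \infty)$ given by S.~Zhang \cite{Z1}.

\smallskip

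To prove upper bounds we smooth each divisor $D$ into a nef hermitian line bundle, and we apply the effective Hilbert--Samuel inequality of Yuan and T.~Zhang \cite{YZ}. Smoothing a Galois orbit is a device from equidistribution theory \cite{FR}. For Theorem~3 we must count lattice points in non-convex bodies of growing dimension. When $t > t_0$ the last successive minimum of the relevant lattices is exponentially small, and we show that the height is nearly constant on most cells. Reducible divisors are removed by treating small and large components separately, as in \cite{Ch}.

\section{Irreducible divisors and nef classes}

\subsection{ \ }

Let $r = [F:\QQ]$. Metrics are smooth and invariant under complex conjugation, and tensor products are written additively. A {\it class} is an element of $\widehat{\Pic} (X) \otimes \QQ$. It is {\it nef} if its Chern form is semi-positive and its height is nonnegative on every irreducible divisor, horizontal or vertical. Replacing $\bar L$ and $t$ by $\bar L / \delta$ and $t/\delta$, {\it we assume in Sections 1 to 3 that $\bar L$ is a class of degree one}. Hence $\lambda (t) = t - \bar L^2 / 2$. The integer $d$ is large, $n = d+1-g$, and constants do not depend on $d$.

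\smallskip

We write $\bar N (f)$ for $\bar N$ with its metric multiplied by $e^{-f}$. With the convention $dd^c \log \vert z \vert = \delta_0$ we have $c_1 (\bar N (f)) = c_1 (\bar N) + dd^c f$. For any nonzero section $s$ of $N$ and any class $\bar A$ (\cite{BGS} (3.2.2)),
\begin{equation}\label{int}
\bar N \cdot \bar A = h_{\bar A} (\dv (s)) - \int_{X(\CC)} \log \Vert s \Vert \, c_1 (\bar A) \, .
\end{equation}
By the Hodge index theorem \cite{Fa}, $\Vert \bar Z \Vert^2 = - \bar Z^2$ is a nonnegative quadratic form on classes of degree zero. If $\bar N$ has degree $d$ we put $q(\bar N) = \Vert \bar N - d \bar L \Vert^2$. This number does not change when the metric is multiplied by a locally constant function, and
\begin{equation}\label{hodge}
\bar N^2 = 2d \, \bar L \cdot \bar N - d^2 \bar L^2 - q(\bar N) \, .
\end{equation}

The real vector space $V_N = H^0 (X,N) \otimes_{\ZZ} \RR$ has dimension $rn$. We normalize its Haar measure so that $H^0 (X,N)$ has covolume one. Let $\chi (\bar N)$ be the logarithm of the volume of the unit ball for the sup norm, and $\hat h^0 (\bar N)$ the logarithm of the number of lattice points in that ball. Minkowski's theorem gives
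\begin{equation}\label{mink}
\chi (\bar N) \leq \hat h^0 (\bar N) + rn \log 2 \, .
\end{equation}
For every nef hermitian line bundle $\bar N$ of degree $d \geq 2$, Theorem~B of \cite{YZ} gives
\begin{equation}\label{yz}
\hat h^0 (\bar N) \leq \Big( \frac12 + \frac1d \Big) \bar N^2 + O(d \log d) \, ,
\end{equation}
with a constant depending only on $r$.

\smallskip

We also use two theorems of S.~Zhang (\cite{Z1} Th.~6.3, \cite{Z2} \S~4). If $\bar A$ is a nef hermitian line bundle of positive degree, then $\bar A^2 \geq 0$. If moreover $c > 0$, the sections of every large multiple of $\bar A (c)$ are spanned by sections of sup norm at most one.

\subsection{ \ }\label{Nd}

Call a prime $\fp$ of $\cO_F$ {\it good} if the fiber $X_{\fp}$ is smooth, and {\it bad} otherwise. Let $\bar M$ be a nef class of degree one with positive Chern form. Write $\bar M = \bar A / k$, where $\bar A$ is a hermitian line bundle. For each possible residue of $d$ modulo $k$, choose a sufficiently ample line bundle $R$ on $X$ whose degree has this residue. Give $R$ a metric with Chern form proportional to $c_1 (\bar M)$, and put
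$$
\bar N_d = \frac{d - \deg (R)}{k} \, \bar A + \bar R \, .
$$
The classes $\bar N_d - d \bar M$ form a finite set.

\head{Lemma 1} {\it {\rm i)} We have $\chi (\bar N_d) \geq d^2 \bar M^2 / 2 - O(d \log d)$.

{\rm ii)} For each bad $\fp$, some section of $N_d$ vanishes on no component of $X_{\fp}$.

{\rm iii)} Fix $c > 0$ and a finite set of hermitian line bundles of degree zero. Let $\bar N = \bar N_d (cd) + \bar B_1 + \cdots + \bar B_j$, where the $\bar B_i$ lie in this set and $0 \leq j \leq d^{2/3}$. Then $V_N$ is spanned by integral sections of sup norm at most $e^{-cd/2}$.}

\pf The arithmetic Riemann--Roch theorem \cite{GS} shows that the determinant of cohomology of $\bar N_d$, with its Quillen metric, has degree $d^2 \bar M^2 / 2 + O(d)$. The analytic torsion is $O(d \log d)$ \cite{BV}. Passing from the determinant of cohomology to $H^0$ adds $\log \# H^1 (X,N_d)$, which is nonnegative. Passing from the $L^2$-norm to the sup norm costs $O(d \log d)$, by Gromov's inequality (\cite{GS} Lemma~30). This proves i).

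\smallskip

Let $Z \subset X_{\fp}$ be a finite set meeting all components, and $I_Z$ its ideal. Since $A$ is nef on $X_{\fp}$, Fujita's vanishing theorem \cite{Fu} allows us to choose $R$ such that $H^1 (X_{\fp} , I_Z \otimes N_d) = 0$ for all large $d$. Then $H^1 (X_{\fp} , N_d) = 0$, and the maps $H^0 (X,N_d) \to H^0 (X_{\fp} , N_d) \to H^0 (Z,N_d)$ are onto. This proves ii).

\smallskip

Choose a multiple $\bar A'$ of $\bar A (kc/4)$, of degree at least $2g+1$, whose sections are spanned by sections of norm at most one. We can write
$$
\bar N = \Big( \sum_{i=1}^j (\bar A' + \bar B_i) + a \bar A' + \bar R' \Big) (c') \, , \qquad a \geq 0 \, , \quad c' \geq 3cd/4 \, ,
$$
where $\bar R'$ lies in a finite set and has degree at least $2g+1$. For line bundles of degree at least $2g+1$ on $X_F$, multiplication of sections is surjective \cite{Mu}. So $V_N$ is spanned by products of integral sections, of norm at most $C^{j+1} e^{-3cd/4}$. \fin

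\subsection{ \ }\label{smooth}

Let $\beta$ be a smooth radial probability density with compact support in the unit disc, and $\gamma = \beta * \log \vert \cdot \vert - \log \vert \cdot \vert$. This function is nonnegative and vanishes outside the unit disc. Fix a finite partition of $X(\CC)$ into Borel sets, each relatively compact in a coordinate disc. Given $x \in X(\CC)$, let $z$ be the coordinate attached to the set containing $x$, and put
$$
\gamma_x = \gamma (d (z - z(x))) \, , \qquad \nu_x = \delta_x + dd^c \gamma_x \, .
$$
Then $\nu_x$ is a smooth probability measure of density $O(d^2)$. The integral of $\gamma_x$ against a fixed smooth form is $O(d^{-2})$.

\smallskip

Let $D = \sum x_i$ be an effective divisor on $X(\CC)$, invariant under conjugation and of degree $d$ on each component. Let $\gamma_D$ be the average of $\sum \gamma_{x_i}$ and its conjugate, and let $\nu_D = \delta_D + dd^c \gamma_D \geq 0$. When $D$ comes from a horizontal divisor on $X$, we write $\bar D$ for $\cO (D)$ with the metric $\Vert 1_D \Vert = \exp (-\gamma_D)$. Its Chern form is $\nu_D$. For each fixed class $\bar A$, (\ref{int}) gives
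\begin{equation}\label{AD}
\bar A \cdot \bar D = h_{\bar A} (D) + O(1/d) \, .
\end{equation}

Refine the partition into $O(d^{10})$ cells of diameter at most $d^{-5}$. The {\it type} of $D$ is the list of the numbers of its points in each cell.

\head{Lemma 2} {\it There are $\exp (O(d \log d))$ types. Suppose that two metrics on the same line bundle have Chern forms $\nu_D$ and $\nu_{D'}$, where $D$ and $D'$ have the same type. Then the logarithm of their ratio is locally constant up to $O(1)$.}

\pf The first assertion is clear. If $x$ and $x'$ lie in the same cell, the density of $\nu_x - \nu_{x'}$ is $O(d^3 \cdot d^{-5})$. So $\nu_D - \nu_{D'}$ has bounded density, and its Green potential is bounded. \fin

\subsection{ \ }

\noindent {\bf Proposition 1.} {\it Fix a real number $T$.

{\rm i)} There is a constant $C$ such that $\bar D (C \log d)$ is nef for all $D \in \cP (d,T)$.

{\rm ii)} Every nonempty subset $\Sigma$ of $\cP (d,T)$ satisfies}
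$$
\log \# \Sigma \leq \max_{D \in \Sigma} \frac{\bar D^2}{2} + O(d \log d) \, .
$$

\pf Since $\gamma_D \geq 0$, the bundle $\bar D$ has nonnegative height on every irreducible divisor other than $D$. Fix a metric on the relative dualizing sheaf $\omega$. By adjunction, the restriction of $\omega (D)$ to $D$ is ${\rm Hom}_{\cO_F} (\cO_D , \cO_F)$, and the trace is a section of it. At $x \in D(\CC)$ this section is $dz \otimes 1_D / (z - z(x))$, whose norm is $O(d)$. Therefore
$$
h_{\bar D} (D) \geq - h_{\bar\omega} (D) - O(d \log d) \, .
$$
As $L$ is ample on $X_F$, the quotient $h_{\bar\omega} (D)/d$ is bounded above on $\cP (d,T)$. This proves i).

\smallskip

We claim that $\cP (d,T)$ meets $d^{O(1)}$ classes of $\Pic (X)$. Let $\xi$ be a divisor of degree $d_0 > 0$ on $X_F$. For each geometric point $P$ of $D_F$, the N\'eron--Tate norm of $d_0 P - \xi$ is $O(1)$. So that of $d_0 D_F - d \xi$ is $O(d)$, and the Mordell--Weil theorem leaves $d^{O(1)}$ classes in $\Pic (X_F)$. The degrees of $D$ on the components of the bad fibers lie between $0$ and $d$. By Zariski's lemma and the finiteness of the class group, these data determine the class of $D$ up to a fixed finite group. The claim follows.

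\smallskip

By the claim and Lemma~2, we may assume in ii) that all elements of $\Sigma$ have the same class and the same type. Let $D \in \Sigma$ have maximal height. Any $D' \in \Sigma$ is the divisor of a section $s$ of $\cO (D)$, and $\bar D' \simeq \bar D (\varphi)$ with $\varphi = \log \Vert s \Vert + \gamma_{D'}$. By Lemma~2, $\varphi = c_{\tau} + O(1)$ on the component $X_{\tau}$ attached to an embedding $\tau : F \to \CC$, for some constant $c_{\tau}$. By (\ref{AD}),
$$
\sum_{\tau} c_{\tau} = h_{\bar L} (D') - h_{\bar L} (D) + O(1) \leq O(1) \, .
$$
Using Dirichlet's theorem we multiply $s$ by a unit so that each $c_{\tau}$ is bounded above. Since $\log \Vert s \Vert \leq \varphi$, the section $s$ then has norm at most one in $\bar D (C \log d)$. The square of this nef bundle is $\bar D^2 + O(d \log d)$, and it is $O(d^2)$ by (\ref{hodge}). Now apply (\ref{yz}). \fin

\bigskip

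Because of (\ref{hodge}) and (\ref{AD}), assertion ii) can also be written
\begin{equation}\label{up}
\log \# \Sigma \leq \max_{D \in \Sigma} \Big( d \, h_{\bar L} (D) - \frac{d^2 \bar L^2}{2} - \frac{q(\bar D)}{2} \Big) + O(d \log d) \, .
\end{equation}
We put $\bar M_D = \bar D (C \log d) / d$. This is a nef class of degree one, and
\begin{equation}\label{MD}
\bar A \cdot \bar M_D = \frac{h_{\bar A} (D)}{d} + o(1) \, , \qquad \bar M_D^2 = \frac{\bar D^2}{d^2} + o(1) \, .
\end{equation}

\section{The growth rate of the number of irreducible divisors}

\subsection{ \ }

Define $\sigma (t)$ as in the introduction, with $\sup \emptyset = -\infty$. Let $t_*$ be the infimum of $\bar L \cdot \bar M$ over the nef classes of degree one. Adding a positive constant to $\bar M$ increases $\bar L \cdot \bar M$ and $\bar M^2 / 2$ by the same amount. Together with (\ref{hodge}), this gives
\begin{equation}\label{slope}
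\sigma (t) \leq \lambda (t) \, , \qquad \sigma (t+u) \geq \sigma (t) + u \quad \mbox{for} \ u \geq 0 \, .
\end{equation}
If $\bar M$ and $\bar M'$ have degree one and $\theta$ is rational, then
\begin{equation}\label{conc}
(\theta \bar M + (1-\theta) \bar M')^2 = \theta \bar M^2 + (1-\theta) \bar M'^2 + \theta (1-\theta) \Vert \bar M - \bar M' \Vert^2 \, .
\end{equation}
So, for $t > t_*$, the function $\sigma$ is positive, increasing, concave and continuous.

\head{Theorem 1} {\it If $t < t_*$, the set $\cP (d,t)$ is empty for large $d$. If $t > t_*$,
$$
\log \# \cP (d,t) = \sigma (t) \, d^2 + o(d^2) \, .
$$
In particular $t_* = e(\bar L , \infty)$.}

\pf For $D \in \cP (d,t)$ we have $\bar L \cdot \bar M_D \leq t + o(1)$. This proves the first assertion. By Proposition~1 and (\ref{MD}) it also shows that, for all $t' > t$,
\begin{equation}\label{upper}
\log \# \cP (d,t) \leq \sigma (t') \, d^2 + o(d^2) \, .
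\end{equation}

For the lower bound let $t > t_*$ and $\varepsilon > 0$. Choose a nef class $\bar M_1$ of degree one with $\bar L \cdot \bar M_1 < t$ and $\bar M_1^2 / 2 > \sigma (t) - \varepsilon$. After a small convex perturbation, we may assume that $M_1$ is ample on $X$ and that its Chern form is positive. Take $c > 0$ so small that $\bar M = \bar M_1 (c)$ still satisfies $\bar L \cdot \bar M < t$. Let $\bar N = \bar N_d (cd)$, where $\bar N_d$ is attached to $\bar M_1$ as in \S~\ref{Nd}.

\smallskip

Fix a good prime $\fp$, of residue characteristic $p$. For large $d$, every divisor class of degree $d$ on $X_{\fp}$ contains a closed point, by the prime divisor theorem for curves over finite fields. Since $H^1 (X_{\fp} , N) = 0$, there is a section $s_0$ of $N$ whose divisor on $X_{\fp}$ is one reduced closed point. By Lemma~1 iii) we can modify $s_0$ modulo $p$ so that $\Vert s_0 \Vert_{\rm sup} \leq 1/2$.

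\smallskip

Consider the sections $s = s_0 + ps'$, where $s'$ is integral and $\Vert s' \Vert_{\rm sup} \leq 1/2p$. By Lemma~1 i) and (\ref{mink}), their number is at least
\begin{equation}\label{many}
\exp (d^2 \bar M^2 / 2 - O(d \log d)) \, .
\end{equation}
For each of them $\dv (s) = D + V$, where $V$ is vertical and $D$ is irreducible of degree $d$, as one sees on $X_{\fp}$. Formula (\ref{int}) with $\bar A = \bar M$ shows that nonzero integral sections of $\bar N$ have sup norm at least $e^{-Cd}$. The sections giving a fixed $D$ lie in a lattice of rank $r$, so there are $e^{O(d)}$ of them. Hence (\ref{many}) is also a lower bound for the number of divisors $D$ obtained.

\smallskip

Let $\eta > 0$. Apply (\ref{up}) with $\bar M$ in place of $\bar L$. At most
$$
\exp (d^2 (\bar M^2 / 2 - \eta) + O(d \log d))
$$
of our divisors satisfy $h_{\bar M} (D) \leq d (\bar M^2 - \eta)$. For all the others, (\ref{int}) gives
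$$
h_{\bar M} (V) + \int_{X(\CC)} \big\vert \log \Vert s \Vert \big\vert \, c_1 (\bar M) \leq \eta d + O(1) \, .
$$
There is a constant $C'$, independent of $\eta$, such that $\vert c_1 (\bar L) \vert \leq C' c_1 (\bar M)$ and $\vert h_{\bar L} (E) \vert \leq C' h_{\bar M} (E)$ for every vertical curve $E$. Using (\ref{int}) once more we get
$$
h_{\bar L} (D) \leq d (\bar L \cdot \bar M + C' \eta) + O(1) \, .
$$
If $\eta$ is small these divisors lie in $\cP (d,t)$. Their number is at least $\exp ((\sigma (t) - \varepsilon) d^2)$ for large $d$. \fin

\subsection{ \ }

\noindent {\bf Theorem 2.} {\it For each $t > t_*$ there is a linear form $\ell_t$ on classes, with $\ell_t (\bar L) = t$, which has the following property. Given $\bar A$ and $\eta > 0$, there exists $c > 0$ such that, for large $d$,}
$$
\# \Big\{ D \in \cP (d,t) : \Big\vert \frac{h_{\bar A} (D)}{d} - \ell_t (\bar A) \Big\vert > \eta \Big\} \leq e^{-cd^2} \, \# \cP (d,t) \, .
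$$

When $\bar A = \bar\cO (f)$, the height $h_{\bar A} (D)$ is the sum of $f$ over $D(\CC)$. So the theorem contains the equidistribution of the complex points of almost all $D$.

\pf Call a sequence $\bar M_i$ of nef classes of degree one {\it maximizing} if
$$
\limsup_i \bar L \cdot \bar M_i \leq t \quad \mbox{and} \quad \liminf_i \bar M_i^2 / 2 \geq \sigma (t) \, .
$$
For such a sequence, (\ref{slope}) shows that $\bar L \cdot \bar M_i$ tends to $t$. By (\ref{conc}) with $\theta = 1/2$ and the continuity of $\sigma$, $\Vert \bar M_i - \bar M_j \Vert$ tends to zero. Apply the Cauchy--Schwarz inequality to $\bar M_i - \bar M_j$ and $\bar A - \deg (A) \bar L$. It follows that $\bar A \cdot \bar M_i$ converges. The limit $\ell_t (\bar A)$ does not depend on the sequence, since two sequences can be interlaced.

\smallskip

Suppose that no $c$ has the required property. Along a sequence of degrees, the exceptional set then has $\exp (\sigma (t) d^2 + o(d^2))$ elements. By Proposition~1 it contains divisors $D$ such that the classes $\bar M_D$ form a maximizing sequence. This contradicts (\ref{MD}). \fin

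\subsection{ \ }\label{hyp}

From here to the end of Section~3 we assume that $\mu = c_1 (\bar L)$ is positive and that $L$ has nonnegative degree on all vertical curves. Put
$$
e_0 = \inf_d e(\bar L , d) \, , \qquad t_0 = \bar L^2 - e_0 \, , \qquad \bar L_t = \bar L ((t - \bar L^2)/r) \, .
$$
Then $\bar L \cdot \bar L_t = t$ and $\bar L_t^2 = 2 \lambda (t)$. The class $\bar L_t$ is nef exactly when $t \geq t_0$.

\head{Proposition 2} {\it We have $\sigma (t) = \lambda (t)$ if and only if $t \geq t_0$.}

\pf If $t \geq t_0$, the class $\bar L_t$ gives the equality. Conversely, assume that $\sigma (t) = \lambda (t)$. By (\ref{hodge}) there are nef classes $\bar M_i$ of degree one with $\bar L \cdot \bar M_i \to t$ and $q(\bar M_i) \to 0$. By Cauchy--Schwarz, $\bar A \cdot \bar M_i \to \bar A \cdot \bar L_t$ for every $\bar A$.

\smallskip

Let $D$ be an irreducible horizontal divisor. Take for $\bar A$ the bundle $\bar D$ of \S~\ref{smooth}, built with any small radius in place of $1/d$. By (\ref{int}), $\bar A \cdot \bar M_i \geq 0$, hence $\bar A \cdot \bar L_t \geq 0$. Letting the radius tend to zero, we find that $D$ has nonnegative height for $\bar L_t$. So $\bar L_t$ is nef. \fin

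\section{An asymptotic formula}

\subsection{ \ }\label{pred}

We first define $\Lambda (d,t)$. Give each $N \in \Pic (X)$ of degree $d$ a metric such that $c_1 (\bar N) = d \mu$ and $\bar N \cdot \bar L = dt$. For $s \in V_N$, nonzero on each $X_{\tau}$, put
$$
m_{\tau} (s) = \int_{X_{\tau}} \log \Vert s \Vert \, \mu \, .
$$
The vector $m(s) = (m_{\tau} (s))$ lies in the space $W$ of real vectors $x = (x_{\tau})$ invariant under conjugation. Write $\vert x \vert = \sum_{\tau} x_{\tau}$. If $s$ is integral, (\ref{int}) says that
$$
h_{\bar L} (\dv (s)) = dt + \vert m(s) \vert \, .
$$
Let $\Phi$ be a fundamental parallelotope for the lattice of logarithms of units in the hyperplane $\vert x \vert = 0$, and $w$ the number of roots of unity in $F$. Set
$$
\Omega = \Phi + (-\infty , 0] \cdot (1 , \ldots , 1) \, , \qquad \cR_N = \{ s \in V_N : m(s) \in \Omega \} \, .
$$
An effective divisor of class $N$ and height at most $dt$ comes from exactly $w$ integral points of $\cR_N$.

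\smallskip

Let $\rho_{\fp} (N)$ be the proportion of elements of $H^0 (X,N) / \fp H^0 (X,N)$ which vanish on no component of $X_{\fp}$, and let $\rho (N) = \prod_{\fp} \rho_{\fp} (N)$. We define
$$
\Lambda (d,t) = \frac{1}{w} \sum_{\deg (N) = d} \rho (N) \, \vol (\cR_N) \, .
$$

Multiplication by $(e^{x_{\tau}})$ translates $m$ by $x$ and multiplies volumes by $e^{n \vert x \vert}$. Also, for fixed $N$, the inverse image under $m$ of a bounded set is bounded. It follows that
\begin{equation}\label{push}
m_* (\vol) = K_N \, e^{n \vert x \vert} \, dx
\end{equation}
for some constant $K_N$. In particular $\Lambda (d,t)$ depends neither on $\Phi$ nor on the choice of metrics, and $\Lambda (d,t) = \Lambda (d,0) \, e^{ndt}$.

\head{Theorem 3} {\it Under the hypotheses of \S~{\rm \ref{hyp}} we have, for every fixed $t$,
\begin{equation}\label{logL}
\log \Lambda (d,t) = \lambda (t) \, d^2 + O(d \log d) \, .
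\end{equation}
If $t > t_0$, then
\begin{equation}\label{main}
\# \cP (d,t) = (1 + O(1/d)) \, \Lambda (d,t) \, .
\end{equation}
If $t < t_0$, there exists $c > 0$ such that $\# \cP (d,t) \leq e^{-cd^2} \Lambda (d,t)$ for large $d$.}

\bigskip

The last assertion follows from (\ref{logL}) and (\ref{upper}). Indeed $\lambda - \sigma$ is nonincreasing by (\ref{slope}), and it is positive below $t_0$ by Proposition~2. It is enough to prove (\ref{logL}) for one value of $t$. So we fix $t > t_0$ for the rest of this section, and we put
$$
\lambda = \lambda (t) \, , \qquad c = (t - t_0)/r \, , \qquad \kappa = c/5 \, , \qquad \varepsilon_d = \exp (\lambda d^2 - d^{5/4} / 4) \, .
$$

\subsection{ \ }\label{metrics}

Only line bundles with $\rho (N) > 0$ contribute to either side of (\ref{main}), and we consider no others. They have nonnegative degree on vertical curves.

\smallskip

If $\fp$ is good, $\rho_{\fp} (N) = 1 - {\rm N} \fp^{-n}$. If $\fp$ is bad, pick an element $v$ counted by $\rho_{\fp} (N)$. For each component, pick a linear form which is nonzero at $v$ and kills the sections vanishing on that component. Every element at which these forms take the same values as at $v$ is also counted. Therefore $\rho (N)$ is bounded below by a positive constant.

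\smallskip

Let $\bar N_d$ be attached to the nef class $\bar L_{t_0}$ as in \S~\ref{Nd}. The subgroup of $\Pic (X)$ of generic degree zero is finitely generated. Choose a finite symmetric set of generators, and give them flat metrics such that $\bar B \cdot \bar L = 0$. For flat metrics, the form $-\bar B^2$ is positive definite on the real vector space spanned by this group \cite{Fa}. We may therefore take
\begin{equation}\label{decomp}
\bar N = \bar N_d (cd + O(1)) + \bar B_1 + \cdots + \bar B_j \, , \qquad j = O \big( 1 + q(\bar N)^{1/2} \big) \, ,
\end{equation}
where the $\bar B_i$ are generators. The number of $N$ of degree $d$ with $q(\bar N) \leq y$ is bounded by a polynomial in $y$ which does not depend on $d$.

\smallskip

The unit ball of $V_N$ lies in the set where all $m_{\tau}$ are nonpositive. By (\ref{push}), the volume of that set is $O(\vol (\cR_N))$. So Lemma~1 i) and ii) give
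\begin{equation}\label{lowL}
\Lambda (d,t) \geq \exp (\lambda d^2 - O(d \log d)) \, .
\end{equation}

\subsection{ \ }

For $s \in V_N$ with divisor $D$ on $X(\CC)$, put $\varphi_s = \log \Vert s \Vert + \gamma_D$. This function is smooth, its mean value on $X_{\tau}$ is $m_{\tau} (s) + O(1/d)$, and $\bar N (\varphi_s)$ has Chern form $\nu_D$. Since $\bar N - d \bar L$ is flat,
$$
Q(s) := q(\bar N (\varphi_s)) = q(\bar N) - \int_{X(\CC)} \varphi_s \, dd^c \varphi_s
$$
is the sum of $q(\bar N)$ and the Dirichlet integral of $\varphi_s$. If $s$ is integral with horizontal divisor $D$, then $Q(s) = q(\bar D)$. Define
$$
\cN = \{ N : \rho (N) > 0 , \ q(\bar N) \leq d^{5/4} \} \, , \qquad \cB_N = \{ s \in V_N : \Vert s \Vert_{\rm sup} \leq \exp (d^{2/3}) \} \, .
$$
The set $\cN$ has $d^{O(1)}$ elements.

\head{Lemma 3} {\it {\rm i)} We have $\vol (\cB_N) \leq \exp (\lambda d^2 + O(d^{5/3}))$ and, for all $y \geq 0$,
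$$
\vol \{ s \in \cR_N : Q(s) \geq y \} \leq \exp \Big( \lambda d^2 - \frac13 \max (y , q(\bar N)) + O(d \log d) \Big) \, .
$$

{\rm ii)} If $s \in \cR_N$ and $Q(s) \leq d^{5/4}$, then $N \in \cN$ and $s \in \frac12 \cB_N$.}

\pf Let $G(x,x')$ be the Green kernel of $\mu$ on $X_{\tau}$. It has mean zero, it satisfies $dd^c_x G = \delta_{x'} - \mu$, and $G = \log {\rm dist} (x,x') + O(1)$. The potential of each $\nu_x$ is therefore $O(\log d)$.

\smallskip

Let $\psi$ be either $0$ or a function $\varphi_s - m(s)$. Then $\psi = O(d \log d)$ and, by (\ref{hodge}),
$$
\bar N (\psi)^2 = 2 \lambda d^2 - q(\bar N (\psi)) + O(1) \, .
$$
Consider an irreducible horizontal divisor, and divide all its heights by its degree. Let $h \geq 0$ be its height for $\bar L_{t_0}$. By N\'eron's estimate, its height for each generator $\bar B_i$ is $O(1 + \sqrt h)$. By (\ref{decomp}), its height for $\bar N$ is at least
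$$
(d - C) h - Cd - Cj (1 + \sqrt h) \geq - C' (d + q(\bar N)/d) \, .
$$
Thus $\bar N (\psi + u)$ is nef for some constant $u \geq 0$ with $u = O(d \log d + q(\bar N)/d)$. Twisting by $u$ adds $rnu$ to $\chi$ and $2rdu$ to the self-intersection. So (\ref{mink}) and (\ref{yz}) give
\begin{eqnarray}
\chi (\bar N (\psi)) &\leq &\Big( \frac12 + \frac1d \Big) \bar N (\psi)^2 + r(g+1) u + O(d \log d) \nonumber \\
&\leq &\lambda d^2 - \frac13 \, q(\bar N (\psi)) + O(d \log d) \, . \label{chi}
\end{eqnarray}
The case $\psi = 0$ bounds $\vol (\cB_N)$.

\smallskip

Next, sort the sections in $\cR_N$ with $Q \geq y$ by the type of their divisor, and choose a representative $s$ of each type which occurs. Put $\psi = \varphi_s - m(s)$. The coordinates are bounded above on $\Omega$. By Lemma~2, any $s' \in \cR_N$ of the same type as $s$ satisfies $\log \Vert s' \Vert \leq \varphi_{s'} \leq \psi + O(1)$. Applying (\ref{chi}) and summing over the types, we get i).

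\smallskip

Let $x \in X_{\tau}$. Since $dd^c \varphi_s \geq -d \mu$ and $\gamma_x \geq 0$,
$$
\log \Vert s(x) \Vert \leq \varphi_s (x) = \int \varphi_s \, \nu_x - \int \gamma_x \, dd^c \varphi_s \leq m_{\tau} (s) + \int_{X_{\tau}} \varphi_s \, (\nu_x - \mu) + O(1) \, .
$$
The energy of $\nu_x - \mu$ is $O(\log d)$. By Cauchy--Schwarz the last integral is $O((Q(s) \log d)^{1/2})$, which is $o(d^{2/3})$. This proves ii). \fin

\bigskip

Summing i) over $N$ with $y = 0$, and using (\ref{lowL}), we obtain (\ref{logL}). With $y = d^{5/4}$ we obtain
\begin{equation}\label{tail}
\sum_{N \notin \cN} \rho (N) \, \vol (\cR_N) + \sum_{N \in \cN} \vol \big( \cR_N \smallsetminus {\textstyle\frac12} \cB_N \big) \leq \varepsilon_d \, .
\end{equation}
By (\ref{up}), at most $\varepsilon_d$ divisors in $\cP (d,t)$ satisfy $q(\bar D) > d^{5/4}$. Consequently
\begin{equation}\label{red}
w \, \# \cP (d,t) = \sum_{N \in \cN} \# \{ s \in H^0 (X,N) \cap \cR_N \cap \cB_N : \dv (s) \ \mbox{is prime} \} + O(\varepsilon_d) \, .
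\end{equation}

\subsection{ \ }

We now show that $m$ is stable under small perturbations, away from a negligible set. Let $\eta = e^{-\kappa d / 2}$. For $s \in V_N$ put $E(s) = \{ x \in X(\CC) : \Vert s(x) \Vert < \eta \}$, and let
$$
\cE_N = \{ s \in 2 \cB_N : \mu (E(s)) > d^{-10} \} \, .
$$

\head{Lemma 4} {\it Let $N \in \cN$. Then $\vol (\cE_N) \leq \varepsilon_d$. If $s \in 2 \cB_N \smallsetminus \cE_N$ and $\Vert s' - s \Vert_{\rm sup} \leq e^{-\kappa d}$, then $\vert m_{\tau} (s') - m_{\tau} (s) \vert \leq d^{-2}$ for all $\tau$.}

\pf Let $k = [d^{4/5}]$. Call a tuple $(x_1 , \ldots , x_k)$ of points of $X(\CC)$ {\it separated} if, for $i \ne j$, the point $x_i$ is at distance at least $d^{-10}$ from $x_j$ and from $\bar x_j$. We claim that, for such a tuple, there are $s_1 , \ldots , s_k \in V_N$ with
$$
\Vert s_i \Vert_{\rm sup} \leq 1 \, , \qquad s_i (x_j) = 0 \ \ \mbox{for} \ j \ne i \, , \qquad \Vert s_i (x_i) \Vert \geq \theta := \exp (-Ck \log d) \, .
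$$

Work on the component of $x_i$. Let $Y$ be the sum of those points $x_j$ and $\bar x_j$, $j \ne i$, which lie on it. Define a metric on $\cO (Y)$ by $\log \Vert 1_Y \Vert = \sum_{y \in Y} G(\cdot , y)$. The bundle $N(-Y)$ has Chern form $d' \mu$ with $d' \geq d/2$. It therefore has a section of sup norm one whose norm at $x_i$ is at least $d^{-C}$. This is the usual peak section, given by H\"ormander's estimate and Gromov's inequality, whose constants involve only the Chern form. Multiply this section by $1_Y$, rescale it to sup norm one, and extend it by zero to the other components. We get an element of $V_N \otimes \CC$, and its real or its imaginary part is the required $s_i$.

\smallskip

Let $U$ be the set of $s \in 2 \cB_N$ such that $\Vert s(x_i) \Vert < \eta$ for all $i$. Consider its translates by the vectors $\sum a_i s_i$, where each $a_i \in [0,1/k]$ is an integer multiple of $2 \eta / \theta$. They are disjoint and contained in $3 \cB_N$. Hence
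$$
\vol (U) \leq (2k \eta / \theta)^k \, \vol (3 \cB_N) \, .
$$
If $s \in \cE_N$, the separated tuples in $E(s)^k$ have measure at least $(d^{-10}/2)^k$, because each point excludes a set of measure $O(d^{-20})$. By Fubini's theorem and Lemma~3,
$$
\vol (\cE_N) \leq \exp \big( \lambda d^2 + O(d^{5/3}) + O(k^2 \log d) - \kappa dk/2 \big) \leq \varepsilon_d \, .
$$

For the second assertion put $\Delta = m_{\tau} (s') - m_{\tau} (s)$. On $X_{\tau}$, the function $\log \Vert s' \Vert - \log \Vert s \Vert - \Delta$ is a signed sum of $2d$ functions $G(\cdot , y)$. So it has mean zero and $L^2$-norm $O(d)$. Outside $E(s)$ it equals $-\Delta + O(\eta)$. Integrating it, we find $\Delta = O(\eta + d \, \mu (E(s))^{1/2}) = O(d^{-4})$. \fin

\subsection{ \ }

\noindent {\bf Proposition 3.} {\it Let $N \in \cN$. Let $\Gamma$ be a subgroup of $H^0 (X,N)$, of index $I$, which contains $l H^0 (X,N)$ for some positive integer $l \leq e^{\kappa d}$. Then every coset $\Gamma'$ of $\Gamma$ satisfies
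$$
I \cdot \# (\Gamma' \cap \cR_N \cap \cB_N) = (1 + O(1/d)) \, \vol (\cR_N) + O(\varepsilon_d) \, ,
$$
with constants independent of $N$ and $\Gamma'$.}

\pf By (\ref{decomp}) and Lemma~1 iii), $V_N$ is spanned by elements of $\Gamma$ of norm $O(l e^{-cd/2})$. So $\Gamma$ has a fundamental domain $\Pi$ inside the ball of radius $e^{-\kappa d}$. The cells $s + \Pi$, $s \in \Gamma'$, tile $V_N$, and each has volume $I$.

\smallskip

Use the sup norm on $W$. Let $\Omega^+$ be the closed $d^{-2}$-neighborhood of $\Omega$, and let $\Omega^-$ be the set of points whose closed $d^{-2}$-neighborhood lies in $\Omega$. By (\ref{push}), the sets $\cR^{\pm} = m^{-1} (\Omega^{\pm})$ have volume $(1 + O(1/d)) \vol (\cR_N)$.

\smallskip

Consider the union of the cells with $s \in \cR_N \cap \cB_N$. By Lemma~4 it is contained in $\cR^+ \cup \cE_N$, and it contains $(\cR^- \cap \frac12 \cB_N) \smallsetminus \cE_N$. We conclude by (\ref{tail}) and the bound for $\vol (\cE_N)$. \fin

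\subsection{ \ }

We can now prove (\ref{main}). The sections which vanish on no component of a bad fiber form a union of cosets modulo a fixed integer. Its density is $\rho (N) (1 + O(2^{-n}))$. By Proposition~3, the number of these sections in $\cR_N \cap \cB_N$ is
$$
(1 + O(1/d)) \, \rho (N) \, \vol (\cR_N) + O(\varepsilon_d) \, .
$$
By (\ref{lowL}) and (\ref{tail}), the sum of these numbers over $\cN$ is $(1 + O(1/d)) \, w \Lambda (d,t)$. In view of (\ref{red}), it remains to show that only $O(\Lambda (d,t)/d)$ of these sections have a divisor which is not prime.

\smallskip

A component $E$ of such a divisor is either horizontal or a good fiber. Put
$$
k(E) = \deg (E) \, , \qquad u(E) = h_{\bar L} (E) - e_0 \deg (E) \geq 0 \, ,
$$
and call $k(E) + u(E)$ the {\it size} of $E$. A good fiber $X_{\fp}$ has $k = 0$ and $u = \log {\rm N} \fp$. Fix a nonconstant rational function on $X_F$. Its value at a point of a horizontal $E$, if finite, has degree at most $rk$ over $\QQ$, and the coefficients of its minimal polynomial are at most $\exp (O(k+u))$. So, for $k \geq 1$,
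\begin{equation}\label{crude}
\# \{ E : k(E) = k , \ u(E) \leq u \} \leq \exp (C_0 \, k (k+u)) \, .
\end{equation}
Fix a positive number $\epsilon < \min (1/2 , \kappa , \kappa / 2C_0)$.

\smallskip

Suppose first that $\dv (s)$ has a component $E$ of size at most $\epsilon d$. If $E = X_{\fp}$, then $s$ lies in $\fp H^0 (X,N)$, a subgroup of index ${\rm N} \fp^n$. If $E$ is horizontal of degree $k$, let $l = [e^{\kappa d}]$. Then $s$ lies in $H^0 (X,N(-E)) + l H^0 (X,N)$, a subgroup of index at least $l^k$ by Riemann--Roch. Proposition~3 applies to both subgroups. The sum of the inverse indices is at most
$$
\sum_{\fp} {\rm N} \fp^{-n} + \sum_{k \geq 1} e^{C_0 \epsilon dk} \, l^{-k} \, ,
$$
which is exponentially small in $d$. Since $\rho (N)$ is bounded below, these sections are negligible.

\smallskip

Suppose next that $\dv (s) = E_1 + \cdots + E_j$, where $j \geq 2$ and all sizes exceed $\epsilon d$. Put
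$$
a = \bar L^2 / 2 - e_0 \, , \qquad b = t - e_0 \, , \qquad x_i = k(E_i)/d \, , \qquad y_i = u(E_i)/d \, .
$$
We have $a = \bar L_{t_0}^2 / 2 \geq 0$, $b - a = \lambda$ and $b - 2a = t - t_0$. Moreover $\sum x_i = 1$, $\sum y_i \leq b$ and $x_i + y_i > \epsilon$, so $j$ is bounded. Uniformly for bounded $x$ and $y$,
$$
\# \{ E : k(E) = xd , \ u(E) \leq yd \} \leq \exp \big( (xy - ax^2) \, d^2 + o(d^2) \big) \, .
$$
This follows from (\ref{up}) when $x$ stays away from zero, from (\ref{crude}) when $x$ is small and positive, and from the trivial count of primes when $x = 0$. Only $d^{O(1)}$ choices exist for the degrees of the $E_i$ and the integer parts of the $u(E_i)$. So it suffices to bound the exponent $f = \sum (x_i y_i - a x_i^2)$.

\smallskip

Let $x_1$ be the largest of the $x_i$. Then
\begin{eqnarray}
f &\leq &b x_1 - a x_1^2 - \sum_{i \geq 2} (x_1 - x_i) \, y_i \nonumber \\
&\leq &\lambda - (1 - x_1)(t - t_0) - (x_1 - x_2) \, y_2 \, . \nonumber
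\end{eqnarray}
If $1 - x_1 \geq \epsilon / 2$ we get $f \leq \lambda - \epsilon (t - t_0)/2$. Otherwise $x_2 < \epsilon / 2$, hence $y_2 > \epsilon / 2$ and $x_1 - x_2 > 1/2$, and we get $f \leq \lambda - \epsilon / 4$. By (\ref{lowL}), these divisors are negligible as well. This ends the proof of Theorem~3.

\subsection{ \ }

\noindent {\bf Corollary.} {\it Let $t > t_0$. For all but a proportion $O(1/d)$ of the divisors $D \in \cP (d,t)$, the Galois group acting on the $d$ geometric points of $D_F$ contains the alternating group.}

\pf Let $\fp$ be a good prime, and $l$ a prime number with $d/2 < l < 3d/4$. By Weil's bound, $X_{\fp}$ has at least ${\rm N} \fp^l / 2l$ closed points of degree $l$. A proportion at least ${\rm N} \fp^{-l} / 2$ of the sections of $N$ on $X_{\fp}$ are nonzero and vanish at a given one of them. These events are disjoint as the point and $l$ vary, so their total proportion is at least $c_1 / \log d$, with $c_1 > 0$.

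\smallskip

Take the $[\sqrt d \,]$ good primes of smallest norm. The sections for which no such event occurs at any of them have density at most $(1 - c_1 / \log d)^{[\sqrt d \,]}$. They are defined by congruences modulo an integer of size $e^{o(d)}$. By Proposition~3 and (\ref{red}) they are negligible. For the other divisors, the field of $D$ has a prime of residue degree $l$ over $F$. The Galois group is then transitive and contains an $l$-cycle, and Jordan's theorem applies. \fin

\section{Varieties of higher dimension}

\subsection{ \ }

\noindent {\bf Proposition 4.} {\it Given $l \geq 2$, $T > 0$ and $\varepsilon > 0$, there is a closed subset $Y$ of ${\mathbb A}^l_{\QQ}$, of dimension at most one, with the following property. For large $d$, at most $\exp (\varepsilon d^2)$ algebraic points outside $Y$ have degree at most $d$ and coordinates of absolute logarithmic Weil height at most $T$.}

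\pf Assume first that $l = 2$, and let $(x,y)$ satisfy the bounds on degree and height. We use the relative Siegel lemma (\cite{BG} \S~2.9) in this form: given $2d$ monomials of degree at most $b$, some nonzero integral combination of them vanishes at $(x,y)$ and has coefficients at most $\exp (C(b + \log d))$. Here $C$ depends only on $T$.

\smallskip

Apply this with $b = [2 \sqrt d \,] + 1$, and take an irreducible factor $P$ which vanishes at $(x,y)$. Let $a \leq b$ be its degree. By Gelfond's inequality its coefficients are at most $\exp (O(\sqrt d))$. So there are $\exp (O(d^{3/2}))$ possibilities for $P$.

\smallskip

Fix a graded monomial order. The monomials not divisible by the leading monomial of $P$ are independent modulo $P$, and there are $a$ of them in each degree $\geq a$. The first $2d$ of them therefore have degree $O(d/a)$. Siegel's lemma gives a combination $P'$ of them which vanishes at $(x,y)$ and has coefficients at most $\exp (O(d/a))$. As $P'$ is prime to $P$, these polynomials have $O(d)$ common zeros. Hence the number of points with $a \geq a_0$ is at most
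$$
\exp (C' d^2 / a_0 + O(d^{3/2})) \, ,
$$
where $C'$ depends only on $T$. Fix $a_0 > C' / \varepsilon$.

\smallskip

If $a < a_0$, the rational polynomials of degree less than $a_0$ which vanish at $(x,y)$ form a nonzero vector space. Over $\bar\QQ$ it is cut out by evaluation at no more than $a_0^2$ conjugates of $(x,y)$. So its height is bounded in terms of $a_0$ and $T$, and by Northcott's theorem only finitely many such spaces occur. Choose a nonzero element in each, and let $P_0$ be their product. The zero set of $P_0$ has the required property.

\smallskip

For general $l$, construct $P_0$ with $\varepsilon / l$ in place of $\varepsilon$. Define $Y$ by the equations $P_0 (x_i , x_j) = 0$, $i \ne j$. It has dimension at most one. Outside $Y$ we have $P_0 (x_i , x_j) \ne 0$ for some $i \ne j$, and there are at most $\exp (\varepsilon d^2 / l)$ choices for this pair of coordinates. Let $x_k$ be another coordinate. Either $P_0 (x_i , x_k) \ne 0$, and the same bound applies, or $x_k$ is a root of the nonzero polynomial $P_0 (x_i , \cdot)$. Multiplying the bounds, we get the result. \fin

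\subsection{ \ }

Let ${\mathcal V}$ be an integral scheme, projective and flat over $S$, whose generic fiber $V$ has positive dimension. Let $\bar L$ be a smooth hermitian line bundle on ${\mathcal V}$, ample on $V$. Denote by $\cP_V (d,t)$ the set of closed points $x$ of $V$ such that
$$
\deg (x) \leq d \quad \mbox{and} \quad h_{\bar L} (\overline{\{ x \}}) \leq t \deg (x) \, .
$$
Here $d$ runs over all positive integers.

\smallskip

Let $C \subset V$ be an integral curve. Let $F'$ be the field of constants of its normalization, and $f = [F' : F]$. A desingularization of the closure of $C$ in ${\mathcal V}$ is a curve over $\cO_{F'}$ to which Theorem~1 applies. If $\sigma$ is its growth rate for the pull-back of $\bar L$, we put
$$
\sigma_C (t) = f^{-2} \max (0 , \sigma (ft)) \, .
$$

\head{Theorem 4} {\it For all real $t$ outside a countable set,
$$
\lim_{d \to \infty} \frac{\log (1 + \# \cP_V (d,t))}{d^2} = \max_C \sigma_C (t) \, .
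$$
When this number is positive, the maximum is attained by finitely many curves. They contain all but a proportion $O(e^{-cd^2})$ of $\cP_V (d,t)$, for some $c > 0$.}

\pf There are countably many curves $C$. For each of them we exclude the one value of $t$ which is not covered by Theorem~1. For the other values, Theorem~1 gives
$$
\log (1 + \# (C \cap \cP_V (d,t))) = \sigma_C (t) \, d^2 + o(d^2) \, .
$$
Cover $V$ by finitely many affine charts. Since $L$ is ample on $V$, the coordinates of the points of $\cP_V (d,t)$ have bounded Weil height. Let $\varepsilon > 0$. By Proposition~4, there is a finite set of curves in $V$ which contain all but $O(\exp (\varepsilon d^2))$ points of $\cP_V (d,t)$. It follows that the limit exists and equals $\sup_C \sigma_C (t)$.

\smallskip

Two distinct curves meet in finitely many points, so every curve with $\sigma_C (t) > \varepsilon$ belongs to this finite set. If the supremum is positive, we take $\varepsilon$ smaller than it, and the remaining assertions follow. \fin

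\end{document}
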